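\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newenvironment{proof}{\par\noindent{\bf proof:}\par}{\hfill$\square$\par\medskip}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tail}{\operatorname{tail}}
\newcommand{\sinc}{\operatorname{sinc}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\eq}[1]{eq.~(\ref{#1})}

\begin{document}
\sloppy

\begin{center}
{\large\bf A matrix model for rank testing and fidelity estimation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

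\begin{abstract}
We determine, up to constant factors, how many copies are needed to test with two-sided error whether a quantum state has rank at most $r$, and how many are needed to estimate the fidelity of two unknown states, one of which has rank at most $r$. At accuracy $\eps$ the answers are $\NN(r,\eps)$ and $\NN(r,\eps^2)$, where
$$\NN(r,\delta)=\min\Big\{\frac{r^2}{\delta\log^2(er)},\ \frac{r^2}{\delta^2\log^4(er)}\Big\},$$
and they do not grow with the ambient dimension.
As an application, we show that two-sided testing of matrix product states needs a nearly linear number of copies in the length of the chain, as soon as the bond dimension exceeds a constant times the logarithm of that length. We find the exact order for polynomial bond dimension.
The method is to treat means of observables as functions of a full matrix, which parallels Eynard's exact matrix integral for plane partitions.
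\end{abstract}

\section{Introduction}

Learning an unknown $d$-dimensional quantum state takes about $d^2$ copies of it. Very often one wants only one number or one bit about the state, and a basic question of quantum statistics is how much can then be saved \cite{MdW}. Two standard examples are the rank, which governs the entanglement of pure states and the size of tensor networks, and the fidelity, which is the usual figure of merit for comparing two states.

For the rank, O'Donnell and Wright \cite{OW} proved that $\Theta(r^2/\eps)$ copies are necessary and sufficient if the test may never reject a state of rank $r$. For ordinary two-sided tests their lower bound was $\Omega(r/\eps)$.
The subject has moved quickly in 2026. Fanizza, O'Donnell and Wadhwa \cite{FOW} and Wang \cite{Wang} proved nearly quadratic lower bounds for a whole family of problems, including rank testing. Pelecanos, Spilecki, Tang and Wright \cite{PSTW} showed that the spectrum can be estimated with $o(d^2)$ copies. The exact orders are now known for the spectrum \cite{BST}, the entropy \cite{CGW1} and the trace distance \cite{CGW2}.

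Rank testing is listed as an open problem by Bakshi, Singh and Tan \cite{BST}. Their spectrum estimator gives a test with $O(\NN(d,\eps^2))$ copies, which has $d$ in place of $r$ and $\eps^2$ in place of $\eps$.
For the fidelity, the best upper bound that we know of is $O(r^2/\eps^2)$, and it assumes either that both ranks are at most $r$ \cite{LT}, or that one of the states is known \cite{WangRef,LJ}. For two unknown states with only the smaller rank bounded, the bounds of \cite{GP,UNWT} have higher powers of $1/\eps$.

We settle both problems with a matrix formulation which has a parallel in the statistical physics of tilings. Eynard \cite{Eynard} showed that non-intersecting particles on a lattice are described exactly, at finite size, by a matrix integral. One Fourier transforms the jumps, and reads the resulting determinant as a Harish-Chandra--Itzykson--Zuber integral. This adds angular variables which the particles did not have.
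The Young diagram measured on copies of a quantum state is such a particle system, and the same steps write its law as a matrix integral. In the full matrix of the state, the variance of every estimator is an explicit sum of squares. Bounding all the squares gives our estimators, and keeping only some off-diagonal ones gives our lower bounds. Moreover the matrix formulation survives the addition of an external field, which is what the fidelity requires.

\subsection{Main results}

The problems are defined precisely in section \ref{secproblems}. Throughout, $c,C$ are positive absolute constants which may change from line to line, $\asymp$ means equality up to such constants, and $\eps_0$ is a small absolute constant. We write
\begin{equation}\label{defN}
\NN_k(r,\delta)=\min\Big\{\frac{r^2}{\delta k^2},\ \frac{r^2}{\delta^2k^4}\Big\},
\qquad \NN(r,\delta)=\NN_{\log(er)}(r,\delta).
\end{equation}

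\noindent{\bf Theorem \ref{thrank}:}
{\em In any dimension $d\geq 2r$ and for $\eps\leq\eps_0$, testing whether a state has rank at most $r$ or is $\eps$-far from all such states takes $\asymp\NN(r,\eps)$ copies.}

\medskip
\noindent{\bf Theorem \ref{thfid}:}
{\em In any dimension $d\geq\max(r,2)$ and for $\eps\leq\eps_0$, estimating within $\eps$ the fidelity of two unknown states, one of which has rank at most $r$, takes $\asymp\NN(r,\eps^2)$ copies.}

\medskip
The case $r=d$ covers two arbitrary states. At fixed accuracy their fidelity costs $d^2/\log^4d$ copies.

Our third result concerns matrix product states of bond dimension $r$ on $L$ sites. Soleimanifar and Wright \cite{SW} gave a test with $O(Lr^2/\eps^2)$ copies. Lovitz and Lowe \cite{LL} proved that this is nearly optimal for one-sided tests when $r\gtrsim\log L$, whereas the two-sided lower bounds of \cite{SW,CWZ} grow only like $\sqrt L$.

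\medskip
\noindent{\bf Theorem \ref{thMPS}:}
{\em For $r\geq C\log L$, the bound $Lr^2/\eps^2$ is optimal up to logarithms for two-sided tests too. When $r$ grows like a power of $L$, the exact order is $Lr^2/(\eps^2\log^2r)$.}

\medskip
In the first two theorems the main novelty is the upper bounds. Lower bounds with the logarithms of \eq{defN} were discovered by Wang \cite{Wang}, see also \cite{FOW,LJ}, and we claim no priority for that half. We give a short independent proof, with the small error term which the third theorem needs.

Several other ingredients are borrowed. Estimating an approximation without bias, and matching moments for the converse, is the strategy of the classical theory \cite{VV,WY}, applied to support size testing in \cite{FH} and to quantum states in the works above. Theorem \ref{thParseval} is a form of the Poisson chaos expansion \cite{LP} and of the quantum Hoeffding decomposition \cite{GB}. The block matrices of section \ref{secexpansion} are an instance of the linearization trick \cite{HT}.

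\section{Some problems of quantum statistics}\label{secproblems}

\subsection{Rank, fidelity, matrix product states}

A state is a positive semidefinite matrix of trace 1. We write $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms. The distance between states is $\frac12\|\rho-\sigma\|_1$. A procedure may apply any joint measurement to its copies, and must succeed with probability at least $2/3$ on each admissible input.

\smallskip
$\bullet$ Let $\tail_r(\rho)$ be the sum of all eigenvalues of $\rho$ except the $r$ largest. This is the distance from $\rho$ to the states of rank at most $r$ \cite{OW}. We call $n_{\rm rank}$ the least number of copies of a state on $\C^d$ needed to distinguish $\rank\rho\leq r$ from $\tail_r(\rho)\geq\eps$.

\smallskip
$\bullet$ The fidelity is $F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$. We call $n_{\rm fid}$ the least number of copies of two states on $\C^d$ needed to estimate $F$ within $\eps$, given that $\min(\rank\rho,\rank\sigma)\leq r$.

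\smallskip
$\bullet$ A vector of $(\C^d)^{\otimes L}$ is a matrix product state of bond dimension $r$ if its reduced matrix on the sites $1,\dots,j$ has rank at most $r$ for every $j$. We call $n_{\rm MPS}$ the least number of copies of a pure state needed to decide whether it is of this form, or at distance at least $\eps$ from all states of this form.

\subsection{The rate}

Changing $r$, $k$ or $\delta$ by a bounded factor changes $\NN_k(r,\delta)$ by a bounded factor. By separating the cases $\delta k^2\leq1$ and $\delta k^2\geq1$, one checks that
\begin{equation}\label{rate}
n=\NN_k(r,\delta),\quad \nu=\min(r,\sqrt n)\qquad\Longrightarrow\qquad \frac{r\nu}{k^2}=\delta n .
\end{equation}
If $\delta\leq1\leq k$, we also have $n\geq r^2/(\delta k^4)$ and hence $\nu\geq r/k^2$.

\subsection{Poisson samples}

Let $M\geq0$ be a $D\times D$ matrix. A Poisson sample of intensity $M$ consists of $N$ copies of $M/\Tr M$, where $N$ is Poisson with mean $\Tr M$. If that mean is $n$, then
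\begin{equation}\label{poisson}
\PP(N>20n)\leq 1/20,\qquad \PP(N<n/2)\leq e^{-n/8}.
\end{equation}
These bounds let us pass between Poisson samples and samples of fixed size.

An observable is a sequence $O=(O_N)$ of operators on $(\C^D)^{\otimes N}$ which commute with the permutations of the factors. Its mean is
\begin{equation}\label{defmean}
\langle O\rangle_M=e^{-\Tr M}\sum_{N\geq0}\frac1{N!}\Tr\big(O_NM^{\otimes N}\big).
\end{equation}

\subsection{Young diagrams and non-intersecting particles}\label{secyoung}

Let $\Pi_\lambda$ be the isotypic projectors of the symmetric group on $(\C^D)^{\otimes N}$. Measuring them produces a random Young diagram $\lambda$, whose law for a Poisson sample we denote by $\PP_M$. Let $a_1\geq\dots\geq a_D$ be the eigenvalues of $M$. We use three standard facts, see \cite{OW}.

\smallskip
(a) An operator which commutes with the permutations and with all $U^{\otimes N}$, $U\in U(D)$, is a combination of the $\Pi_\lambda$. In particular, copies of a Haar-rotated state $U\rho U^*$ can be simulated from $\lambda$ alone.

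\smallskip
(b) Let letters $i=1,\dots,D$ arrive during $[0,1]$ as independent Poisson processes of rates $a_i$. The number of rows of $\lambda$ has the law of the length of the longest strictly decreasing subsequence of the resulting word.

\smallskip
(c) With $h_i=\lambda_i-i+D$ and $\Delta(a)=\prod_{i<j}(a_i-a_j)$,
\begin{equation}\label{walkers}
\PP_M(\lambda)=\frac{\Delta(h)}{\Delta(a)}\,\det\Big(e^{-a_i}\frac{a_i^{h_j}}{h_j!}\Big).
\end{equation}
This is the law at time 1 of $D$ particles which start packed, jump at rates $a_i$, and are conditioned never to meet \cite{OC}.

\section{Matrix model}\label{secMM}

In \eq{walkers} the dependence on the rates is hidden in a ratio of determinants. We first remove that ratio, and then prove two results on functions of the full matrix.

\subsection{From the particles to a matrix integral}

We follow the steps of \cite[section 3]{Eynard}. The jumps of one particle have the Fourier representation
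$$e^{-a}\frac{a^h}{h!}=\oint_{|u|=1}\frac{du}{2i\pi u}\,u^{-h}\,e^{a(u-1)}.$$
The determinant in \eq{walkers} thus becomes the average over the torus of $\frac1{D!}e^{-\Tr M}\det(u_i^{-h_j})\det(e^{a_iu_j})$. By the Harish-Chandra--Itzykson--Zuber formula \cite{HC,IZ},
$$\det(e^{a_iu_j})=\frac{\Delta(a)\Delta(u)}{\prod_{j<D}j!}\int_{U(D)}dV\,e^{\Tr MV{\rm diag}(u)V^*}.$$
The factor $\Delta(a)$ cancels, and the multipliers $u_j$ combine with the angles $V$ into one unitary matrix $U$. Weyl's formulae then give, with $s_\lambda$ the character of $U(D)$,
\begin{equation}\label{MM}
\PP_M(\lambda)=s_\lambda(1)\int_{U(D)}dU\ \overline{s_\lambda(U)}\ \Phi_U(M),\qquad \Phi_U(M)=e^{\Tr M(U-1)}.
\end{equation}
As a character expansion, \eq{MM} is classical. It exhibits the mean of a statistic as a function of all the $D^2$ entries of $M$, built from the plane waves $\Phi_U$. On plane waves, second moments are immediate.

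\subsection{Variance of an observable}

Let $\Phi$ be an entire function on complex $D\times D$ matrices, not necessarily invariant under conjugation. We define the operator $\Phi^{(m)}(M)$ on $(\C^D)^{\otimes m}$ by
$$\Tr\big(\Phi^{(m)}(M)\,E_1\otimes\dots\otimes E_m\big)=\partial_{E_1}\cdots\partial_{E_m}\Phi(M),$$
and the observable $\hat\Phi$ by $\hat\Phi_N=(e^{\Tr}\Phi)^{(N)}(0)$. By Taylor's formula, $\hat\Phi$ is the unique observable with $\langle\hat\Phi\rangle_M=\Phi(M)$. It is Hermitian if $\Phi$ is real on positive matrices. For $M=ZZ^*$ with $Z$ square, we introduce the seminorms
$$V_m(\Phi)=\frac1{\sqrt{m!}}\,\big\|\Phi^{(m)}(M)\,Z^{\otimes m}\big\|_2 .$$

\begin{theorem}\label{thParseval}
For every entire $\Phi$ and every $M\geq0$ we have, in $[0,\infty]$,
\begin{equation}\label{parseval}
\langle\hat\Phi^*\hat\Phi\rangle_M=\sum_{m\geq0}V_m(\Phi)^2 .
\end{equation}
If $\hat\Phi$ is Hermitian and the sum is finite, measuring $\hat\Phi$ gives an unbiased estimator of $\Phi(M)$, with standard deviation at most $\sum_{m\geq1}V_m(\Phi)$.
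\end{theorem}

\begin{proof}
For any complex matrix $U$ we have $(\hat\Phi_U)_N=U^{\otimes N}$ and $\Phi_U^{(m)}=\Phi_U\,(U-1)^{\otimes m}$. For a pair of plane waves, the polarized form of \eq{parseval} therefore reads
$$e^{\Tr M(U^*V-1)}=\overline{\Phi_U(M)}\ \Phi_V(M)\ e^{\Tr M(U^*-1)(V-1)},$$
which is true. The series on both sides converge locally uniformly in $(U^*,V)$, so we may differentiate them. At $U=V=1$ this proves \eq{parseval} for polynomials. At $U=V=0$ it proves it for polynomials times $e^{-\Tr}$.

For general $\Phi$, let $\Phi_j$ be its Taylor polynomial of degree $j$ at the point $M$. The right hand side for $\Phi_j$ is a partial sum of the one for $\Phi$. Since $\Phi_j\to\Phi$ locally uniformly, Fatou's lemma gives ``$\leq$''.
Next let $\Phi_j$ be $e^{-\Tr}$ times the Taylor polynomial of $e^{\Tr}\Phi$ at $0$. Now the left hand side is a partial sum, and Fatou's lemma gives ``$\geq$''.
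The last claim follows from $V_0(\Phi)=|\Phi(M)|$.
\end{proof}

\subsection{A loop identity}

Let $\mathcal A$ be any set of Young diagrams and $\Phi(M)=\PP_M(\mathcal A)$. By \eq{defmean}, $\Phi$ is entire. It is invariant under conjugation by $U(D)$, hence by $GL(D)$. Since $\hat\Phi$ is a projector, theorem \ref{thParseval} gives $V_m(\Phi)\leq1$ for all $m$.

\begin{theorem}\label{thloop}
Let $M\geq0$ be diagonal. Let $B_0,\dots,B_l$, $l\geq1$, be disjoint sets of indices of sizes $\mu_j\geq 1$, on which $M$ takes distinct values $a_j>0$. Put $P(z)=\prod_j(z-a_j)$, and let $\phi_j$ be the common value of $\partial\Phi/\partial M_{ii}$ for $i\in B_j$. Then
\begin{equation}\label{loopbound}
\Big|\sum_{j=0}^l\frac{\phi_j}{P'(a_j)}\Big|^2\leq\frac1{l!\,\prod_j\mu_ja_j}.
\end{equation}
\end{theorem}

\begin{proof}
Take an oriented loop $i_0\to i_1\to\dots\to i_l\to i_0$ which visits each $B_j$ once. Add small numbers $t_0,\dots,t_l$ to the entries of $M$ along its edges. The block on these indices then has characteristic polynomial $P(z)-t$, with $t=\prod t_j$. Its eigenvalues are distinct, and equal $a_j+t/P'(a_j)+O(t^2)$. By invariance $\Phi$ depends only on $t$, and
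$$\frac{\partial^{\,l+1}\Phi}{\partial M_{i_0i_1}\cdots\partial M_{i_li_0}}=\sum_j\frac{\phi_j}{P'(a_j)}.$$
On the other hand, with $m=l+1$,
$$1\geq V_m(\Phi)^2=\frac1{m!}\sum_{b_1,c_1,\dots,b_m,c_m}\Big|\frac{\partial^m\Phi}{\partial M_{b_1c_1}\cdots\partial M_{b_mc_m}}\Big|^2\prod_{s=1}^mM_{b_sb_s}.$$
There are $l!\prod\mu_j$ loops. Each appears $m!$ times in this sum, with weight $\prod a_j$. Dropping the other terms gives \eq{loopbound}.
\end{proof}

\section{Expansion of spectral observables}\label{secexpansion}

\subsection{Linear statistics in an external field}

Let $Q$ be a Hermitian $D\times D$ matrix and $v\in\R$. Let $g$ be entire and real on $\R$, with $g'$ bounded in horizontal strips. For $M=ZZ^*$ we put
\begin{equation}\label{defH}
H=\begin{pmatrix}-v&Z^*\\ Z&-Q\end{pmatrix},\qquad \Phi_{g,Q,v}(M)=\Tr g(H)-\Tr g(H_0),
\end{equation}
where $H_0$ is $H$ at $Z=0$. With $K_z=(z+v)^{-1}(z+Q)^{-1}$, we have $\det(z-H)/\det(z-H_0)=\det(1-K_zM)$. Hence, on a large circle,
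\begin{equation}\label{contour}
\Phi_{g,Q,v}(M)=-\frac1{2i\pi}\oint g'(z)\,\log\det(1-K_zM)\,dz .
\end{equation}
This shows that $\Phi_{g,Q,v}$ depends on $Z$ only through $M$. Taking larger and larger circles extends it to an entire function of $M$.

Let $G_{ij}(z)$ be the blocks of $(z-H)^{-1}$, and write $S=G_{21}$ and $p(z)=\|S(z)\|_2^2$. We have
\begin{equation}\label{blocks}
G_{11}=\big(z+v-Z^*(z+Q)^{-1}Z\big)^{-1},\quad (z+Q)S=ZG_{11},\quad (z+v)S=G_{22}Z .
\end{equation}
In particular $(Q-v)S=ZG_{11}-G_{22}Z$. For $|\Im z|=\eta$ every block has norm at most $1/\eta$, so
\begin{equation}\label{Sbounds}
\|S\|\leq\frac1\eta,\qquad p\leq\frac{\Tr M}{\eta^4},\qquad p\leq\frac{4\Tr M}{\eta^2\,{\rm dist}(v,{\rm spec}\,Q)^2}.
\end{equation}
The dimension $D$ appears in none of these bounds.

\subsection{Bounds to all orders}

\begin{proposition}\label{propV}
Let $\nu>0$, $m\geq1$ and $\eta_m=\sqrt{40(\nu+m)}$. Let $\mathcal C_m$ be the pair of lines $\Im z=\pm\eta_m$, and assume that
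\begin{equation}\label{hypp}
p(z)\leq 8\nu/\eta_m^2\qquad\hbox{on }\mathcal C_m .
\end{equation}
Then $\Phi=\Phi_{g,Q,v}$ satisfies
\begin{align}
V_m(\Phi)&\leq 5^{-m/2}\int_{\mathcal C_m}|g'(z)|\,|dz|,\label{V1}\\
V_m(\Phi)&\leq 5^{1-m/2}\int_{\mathcal C_m}|g'(z)|\,p(z)\,|dz|\qquad\hbox{if }m\geq2.\label{V2}
\end{align}
\end{proposition}

\begin{proof}
Put $T=(1-K_zM)^{-1}K_z$. When $M$ becomes $M+E$, the logarithm in \eq{contour} changes by $-\sum_m\frac1m\Tr(TE)^m$. Its $m$-th derivative is thus $-\Gamma_mT^{\otimes m}$, where $\Gamma_m$ is the sum of the $(m-1)!$ permutations of the factors which are $m$-cycles. Also $TZ=K_zZ(1-Z^*K_zZ)^{-1}=S$, by \eq{blocks}. Therefore
$$\Phi^{(m)}(M)Z^{\otimes m}=\frac1{2i\pi}\oint g'(z)\,\Gamma_mS(z)^{\otimes m}\,dz .$$
Since $S$ has only real poles and vanishes at infinity, we may move the contour to $\mathcal C_m$.

Let $q=\|S\|^2$. For a permutation $\tau$ with $c(\tau)$ cycles, $\Tr\big(\tau(SS^*)^{\otimes m}\big)$ is a product of $c(\tau)$ traces of powers of $SS^*$, so it lies in $[0,p^{c(\tau)}q^{m-c(\tau)}]$. Each $\tau$ occurs at most $(m-1)!$ times in $\Gamma_m^*\Gamma_m$. Hence
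$$\frac1{m!}\|\Gamma_mS^{\otimes m}\|_2^2\leq\frac1m\sum_\tau p^{c(\tau)}q^{m-c(\tau)}=\frac1m\prod_{j=0}^{m-1}(p+jq).$$
Each factor is at most $(8\nu+m)/\eta_m^2\leq1/5$, which gives \eq{V1}. For \eq{V2}, use $q\leq p$ to bound the first two factors by $2p^2$.
\end{proof}

\subsection{Choice of scales}\label{secscales}

Given $r\geq1$ and $0<\delta\leq1$, both of our estimators use
\begin{equation}\label{scales}
k=\log(er),\qquad n=\NN(r,\delta),\qquad\nu=\min(r,\sqrt n),\qquad\omega=\frac{k}{100\sqrt\nu}.
\end{equation}
From \eq{rate} and the line after it,
\begin{equation}\label{scales2}
\frac r{\omega^2}=10^4\,\delta n,\qquad \nu\geq\frac r{k^2},\qquad\omega\leq C,\qquad\omega\eta_m\geq\frac1{100}.
\end{equation}
Since $4\omega\eta_m\leq0.28\,k+28\,\omega\sqrt m$, we also have
\begin{equation}\label{summ}
\sum_{m\geq1}5^{-m/2}e^{4\omega\eta_m}\leq C\,r^{1/3}.
\end{equation}
The functions $g$ will be built from $\sinc z=(\sin z)/z$. Both $|\sinc z|$ and $|\sinc' z|$ are at most $Ce^{|\Im z|}/(1+|z|)$.

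\section{Indistinguishable spectra}

Theorem \ref{thloop} singles out a direction in which the rates can move without being noticed. We now follow that direction.

\begin{theorem}\label{thpair}
Let $k,r$ be integers with $2\leq k\leq r/4$, let $0<\delta\leq1$, and suppose that $n=\NN_k(r,\delta)\geq k^2$. There are states $\rho_0,\rho_1$ on $\C^D$, with $D\leq2r$, such that
$$\rank\rho_0=r,\qquad\tail_r(\rho_1)\geq c\delta,\qquad F(\rho_1,1/D)-F(\rho_0,1/D)\geq c\sqrt\delta,$$
and the total variation distance between $\PP_{n\rho_0}$ and $\PP_{n\rho_1}$ is at most $re^{-k/2}$.
\end{theorem}

The eigenvalues will be proportional to points near the nodes
$$X=\{0,2,3\}\cup\{1^2,2^2,\dots,k^2\}.$$

\begin{lemma}\label{lemnodes}
Suppose $|y_x-x|\leq1/4$ for all $x\in X$, and let $P_y(z)=\prod_{x\in X}(z-y_x)$. Then $|P_y'(y_0)/P_y'(y_x)|\leq C/x^2$ for $x\neq0$.
\end{lemma}

\begin{proof}
First let $y_x=x$ for all $x$. For $x=j^2$ the absolute value of the ratio is
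$$\frac{2\,k!^2}{(k-j)!\,(k+j)!}\cdot\frac6{|x-2|\,|x-3|}\leq\frac C{x^2}.$$
For $x=2,3$ it is $\frac6x\prod_{j=1}^k|1-x/j^2|^{-1}\leq C$.
Moving the nodes multiplies each difference $|x-x'|$ by a factor between $1-\frac1{2|x-x'|}$ and $1+\frac1{2|x-x'|}$. As $|i^2-j^2|\geq(i-j)^2$, we have $\sum_{x'\neq x}|x-x'|^{-1}\leq C$. So each $P_y'(y_x)$ changes by a bounded factor.
\end{proof}

\noindent{\bf proof of theorem \ref{thpair}:}

$\bullet$ {\em The initial spectrum.} Let $\nu=\min(r,\sqrt n)$ and $\theta=\nu/(200k^2)$, so that $r\theta=\delta n/200$ by \eq{rate}. We give the eigenvalue $\theta x$ the multiplicity
$$\mu_0=\Big\lceil\frac r{10}\Big\rceil,\qquad\mu_x=\Big\lceil\frac r{10x^2}+\frac\nu{10k}\Big\rceil\quad(x\neq0).$$
There are $k+2\leq2k$ nonzero nodes, and $\nu,k\leq\sqrt n$. Hence
$$\sum_{x\neq0}\mu_x\leq0.15\,r+0.2\,\nu+2k<r,\qquad
\sum_x\mu_x\theta x\leq\frac{r\theta}4+\frac\nu{200}(0.2\,\nu+2k)\leq\frac n{50}.$$
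We add $r-\sum_{x\neq0}\mu_x$ further eigenvalues, each at least $\theta$, so as to make the trace equal to $n$. They will not move. This defines a diagonal matrix $M(0)$ of rank $r$, in dimension $D=r+\mu_0$.

\smallskip
$\bullet$ {\em The flow.} In $M(t)$ we replace $\theta x$ by $a_x=\theta y_x(t)$, where
$$\dot y_x=\frac{\mu_0}{\mu_x}\,\frac{P_y'(y_0)}{P_y'(y_x)},\qquad y_x(0)=x .$$
Thus $y_0(t)=t$, and the trace is conserved because $\sum_x1/P_y'(y_x)=0$. As long as lemma \ref{lemnodes} applies, it gives $\mu_x|\dot y_x|\leq C\mu_0/x^2$ for $x\neq0$, and so $|\dot y_x|\leq C$. It therefore applies up to a time $t_1\leq1/4$ which is an absolute constant. Decreasing $t_1$ if necessary, we have
$$\sum_{x\neq0}\mu_x\big|\sqrt{y_x(t_1)}-\sqrt x\big|\leq C\mu_0t_1\leq\tfrac12\mu_0\sqrt{t_1}.$$
Put $\rho_0=M(0)/n$ and $\rho_1=M(t_1)/n$. The $\mu_0$ smallest eigenvalues of $M(t_1)$ equal $\theta t_1$, so $\tail_r(\rho_1)=\mu_0\theta t_1/n\geq c\delta$. Since $F(\rho,1/D)=\Tr\sqrt{\rho/D}$, the fidelity has increased by at least $\frac12\mu_0\sqrt{t_1\theta/(nD)}\geq c\sqrt\delta$.

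\smallskip
$\bullet$ {\em The total variation.} Let $\Phi(M)=\PP_M(\mathcal A)$ and $P(z)=\prod_x(z-a_x)$. Then
$$\frac d{dt}\Phi(M(t))=\sum_x\mu_x\dot a_x\phi_x=\mu_0\theta\,P'(a_0)\sum_x\frac{\phi_x}{P'(a_x)}.$$
We have $|P'(a_0)|\leq\prod_{x\neq0}a_x$. For $x\neq 0$ we have $a_x\leq2\theta k^2=\nu/100$, and so $a_x/\mu_x\leq k/10$. For $t>0$, theorem \ref{thloop} with $l=k+2$ gives
$$\Big|\frac d{dt}\Phi(M(t))\Big|^2\leq\frac{\mu_0\theta}t\,\frac1{(k+2)!}\prod_{x\neq0}\frac{a_x}{\mu_x}\leq\frac{r^2}t\Big(\frac e{10}\Big)^{k+2}\leq\frac{r^2e^{-k}}t .$$
Integrating over $[0,t_1]$ gives $|\PP_{n\rho_1}(\mathcal A)-\PP_{n\rho_0}(\mathcal A)|\leq re^{-k/2}$, for every $\mathcal A$. \hfill$\square$

\section{Rank testing}

\subsection{The test}

\begin{proposition}\label{proptest}
Let $r\geq1$ and $0<\eps\leq1$. There is $n\leq C\NN(r,\eps)$ such that, in every dimension, some test depending only on $\lambda\sim\PP_{n\rho}$ rejects

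$\bullet$ with probability at most $\min(1/r,1/20)$ if $\rank\rho\leq r$,

$\bullet$ with probability at least $19/20$ if $\tail_r(\rho)\geq\eps$.
\end{proposition}

\begin{proof}
Let $M=n\rho$ and $\Lambda=20(r+1)$. Call $M$ {\em heavy} if
$$a_{r+1}\geq\Lambda\qquad\hbox{or}\qquad\sum_i\min(a_i,\Lambda)\geq2(r+1)\Lambda .$$
A matrix of rank at most $r$ is not heavy.

\smallskip
$\bullet$ {\em Heavy states.} Our first rule, which is the test of \cite{OW}, is to reject when $\lambda$ has more than $r$ rows. This never happens if $\rank\rho\leq r$.
If $M$ is heavy, there are $r+1$ disjoint intervals of letters, each of total rate at least $\Lambda$. In the first case take single letters. In the second, close an interval as soon as its sum of $\min(a_i,\Lambda)$ reaches $\Lambda$; that sum is then below $2\Lambda$.
Now wait for a letter of the last interval, then for one of the previous interval, and so on. The mean total waiting time is at most $(r+1)/\Lambda=1/20$. By fact (b) and Markov's inequality, we reject with probability at least $19/20$.

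If $\eps n\geq2(r+1)\Lambda$, every state with $\tail_r(\rho)\geq\eps$ is heavy. This proves the proposition for bounded $r$, and from now on $r$ is large.

\smallskip
$\bullet$ {\em The statistic.} Take the scales of \eq{scales} with $\delta=\eps/(6\cdot10^4)$, and put $\beta=3/\omega^2$. By \eq{scales2}, $\eps n=2r\beta$ and $\beta\geq r/k^4$.
Choose $Q=0$, $v=0$ and $g(z)=-\frac12\sinc^2(\omega z)$. The eigenvalues of $H$ are $\pm\sqrt{a_i}$, so
$$\Phi(M)=\sum_i\big(1-\sinc^2(\omega\sqrt{a_i})\big).$$
This is invariant under conjugation, so $\hat\Phi$ is a function of $\lambda$ by fact (a). Our second rule is to reject when $\hat\Phi>r+r/(160k^4)$. It remains to analyse this rule when $M$ is not heavy.

\smallskip
$\bullet$ {\em The mean.} If $\rank\rho\leq r$, then $\Phi(M)\leq r$. Suppose that $\tail_r(\rho)\geq\eps$. We have $1/\sin^2y\geq1/y^2+1/3$, by the Laurent series for $|y|<\pi$ and trivially otherwise. Hence $1-\sinc^2(\omega\sqrt a)\geq a/(a+\beta)$. As $a_{r+1}<\Lambda\leq40r$,
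$$\Phi(M)\geq\frac{r\,a_{r+1}+\eps n}{a_{r+1}+\beta}=r+\frac{r\beta}{a_{r+1}+\beta}\geq r+\frac r{80k^4}.$$

$\bullet$ {\em The variance.} On $\mathcal C_m$, with $\eta=\eta_m$, the singular values of $S$ are $\sqrt{a_i}/|z^2-a_i|$. Each is at most $\sqrt{a_i}/\eta^2$ and at most $1/\eta$. Thus $p\leq\eta^{-4}\sum_i\min(a_i,\eta^2)$.
If $\nu=\sqrt n$, this is at most $\nu^2/\eta^4\leq\nu/\eta^2$. If $\nu=r$, then $\eta^2\geq\Lambda$, and
$$p\leq\frac1{\Lambda\eta^2}\sum_i\min(a_i,\Lambda)\leq\frac{4r}{\eta^2}.$$
So \eq{hypp} holds. Since $\int_{\mathcal C_m}|g'|\,|dz|\leq Ce^{2\omega\eta_m}$, \eq{V1} and \eq{summ} bound the standard deviation by $Cr^{1/3}$. By Chebyshev's inequality, the second rule errs with probability at most $Ck^8r^{-4/3}$, which is below $1/r$ for large $r$.
\end{proof}

\subsection{The number of copies}

\begin{theorem}\label{thrank}
For $r\geq1$, $d\geq2r$ and $0<\eps\leq\eps_0$, we have $n_{\rm rank}\asymp\NN(r,\eps)$.
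\end{theorem}

\begin{proof}
The upper bound follows from proposition \ref{proptest} and \eq{poisson}.

For the lower bound, first let $r$ exceed a large constant $r_0$. Apply theorem \ref{thpair} with $k=\lceil3\log r\rceil$ and $\delta=C\eps\leq1$, so that $\tail_r(\rho_1)\geq\eps$. Its hypothesis holds because $n\geq r^2/k^4\geq k^2$.
A test using at most $n/2$ copies would distinguish a Haar rotation of $\rho_0$ from one of $\rho_1$. By fact (a) and \eq{poisson}, the total variation between $\PP_{n\rho_0}$ and $\PP_{n\rho_1}$ would be at least $\frac13(1-e^{-n/8})$. But it is at most $r^{-1/2}$.

For $r\leq r_0$, let $\rho_0$ be uniform on $r$ dimensions and $\rho_1=(1-\eps)\rho_0\oplus\eps$. For small $\eps_0$ we have $\tail_r(\rho_1)=\eps$. The distance between $N$ copies of these states is at most $N\eps$, so $n_{\rm rank}\geq1/(3\eps)$.
\end{proof}

\section{Fidelity}

The fidelity depends on the relative position of two eigenbases, so the particles no longer suffice. In the matrix model we only have to switch on the field $Q$.

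\subsection{The estimator}

Take the scales of \eq{scales} with $\delta\leq10^{-5}$. On $\C^d\oplus\C^d$ we put
$$M=n\,(\rho\oplus\sigma),\qquad Z=\sqrt M,\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad W=Z^*JZ .$$
A copy of $M/\Tr M$ is made from one copy of $\rho$ or $\sigma$, chosen by a fair coin. The eigenvalues of $W$ are plus and minus the singular values of $n\sqrt\rho\sqrt\sigma$. Therefore
\begin{equation}\label{W}
\Tr W_+=nF(\rho,\sigma),\qquad\|W\|\leq n,\qquad\rank W\leq2r,\qquad\|Z\|_2^2=2n,
\end{equation}
where $W_+$ is the positive part.

By \eq{scales2}, $\omega\sqrt{n/r}\geq\pi$. We can thus choose $\ell\in[\sqrt{n/r},2\sqrt{n/r}]$ with $\omega\ell\in\pi\mathbb Z$. Let $g$ be a primitive of the probability density
$$g'(x)=\frac{3\omega}{2\pi}\sinc^4(\omega x).$$
For $s>0$ and a compact interval $I\subset[0,\infty)$, define the entire function
\begin{equation}\label{defPhisI}
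\Phi_{s,I}=\int_I\Phi_{g,\,sJ,\,u/s}\ du .
\end{equation}
We shall see that the integrand is a smoothed count of the eigenvalues of $W$ above $u$. Our estimator is $\hat\Phi/n$, where $\Phi$ is the sum of $\Phi_{s,I}$ over the two pairs
\begin{equation}\label{pairs}
(s,I)=\big(4\ell,\,[0,2\ell^2]\big)\qquad\hbox{and}\qquad(s,I)=\big(\ell,\,[2\ell^2,2\ell^2+n]\big).
\end{equation}
We use two values of $s$ so that $v=u/s$ always stays at distance at least $\ell$ from the eigenvalues $\pm s$ of $Q$.

\subsection{The bias}

Fix one of the two pairs. For real $x\neq\pm s$, put
$$W_x=s\,Z^*(x+sJ)^{-1}Z,\qquad\chi(y)=|I\cap(-\infty,y)|,\qquad f_x(y)=\chi(y-sx)-\chi(-sx).$$

\begin{lemma}\label{lemreal}
For every square matrix $Z$ of size $2d$,
\begin{equation}\label{real}
\Phi_{s,I}(ZZ^*)=\int_\R g'(x)\,\Tr f_x(W_x)\,dx .
\end{equation}
\end{lemma}

\begin{proof}
We have $\Tr g(H)-\Tr g(H_0)=\int g'(x)\xi(x)\,dx$, where $\xi(x)$ is the number of positive eigenvalues of $H-x$ minus that of $H_0-x$. These two matrices have the same lower right block $-(x+sJ)$. Its Schur complements are $(W_x-u-sx)/s$ and $(-u-sx)/s$ respectively. By additivity of inertia,
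$$\xi(x)=\sum_w\big({\bf 1}[u<w-sx]-{\bf 1}[u<-sx]\big),$$
where $w$ runs over the eigenvalues of $W_x$. Integrating over $u\in I$ gives \eq{real}.
\end{proof}

The poles of $W_x$ are cancelled by zeroes of $g'$. Indeed $\omega s\in\pi\mathbb Z$ gives $|\sin\omega x|\leq\omega\,\big||x|-s\big|$. Treating $|x|\leq s/2$ and $|x|\geq s/2$ separately, we find $s\,|\sinc\omega x|\leq2\,\big||x|-s\big|$, and thus
\begin{equation}\label{kernel}
\int_\R g'(x)\,\frac{s}{\big||x|-s\big|}\,(1+\omega|x|)\,dx\leq C .
\end{equation}

The function $f_x$ is 1-Lipschitz. By Lidskii's inequality, for Hermitian $A,B$,
\begin{equation}\label{lidskii}
|\Tr f_x(A)-\Tr f_x(B)|\leq\|A-B\|_1 .
\end{equation}
From $s(x+sJ)^{-1}-J=-xJ(x+sJ)^{-1}$ we get $\|W_x-W\|_1\leq2n|x|/\big||x|-s\big|$. Moreover $f_x-\chi$ vanishes at $0$ and is bounded by $2s|x|$, while $W$ has at most $2r$ nonzero eigenvalues. Hence
$$|\Tr f_x(W_x)-\Tr\chi(W)|\leq\frac{2n|x|}{\big||x|-s\big|}+4rs|x| .$$
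By \eq{W}, the terms $\Tr\chi(W)$ of the two pairs add up to $nF$. We integrate against $g'$, and use \eq{kernel}, $s\asymp\sqrt{n/r}$ and \eq{scales2}. The result is
\begin{equation}\label{bias}
|\Phi(M)-nF(\rho,\sigma)|\leq C\,\frac{\sqrt{nr}}\omega\leq C\,n\sqrt\delta .
\end{equation}
This is the only place where the bound on the rank is used.

\subsection{The variance}

Again we fix one of the two pairs.

\smallskip
$\bullet$ {\em The term $m=1$.} The derivative of $Z\mapsto\Phi_{s,I}(ZZ^*)$ in a direction $E$ is $2\Re\Tr(E^*\Phi_{s,I}^{(1)}Z)$. When $Z$ becomes $Z+tE$ with $t>0$, the matrix $W_x$ changes in trace norm by at most
$$\frac s{\big||x|-s\big|}\big(2t\|Z\|_2\|E\|_2+t^2\|E\|_2^2\big).$$
By \eq{real}, \eq{kernel} and \eq{lidskii}, the derivative is at most $C\|Z\|_2\|E\|_2$. So $V_1(\Phi_{s,I})\leq C\sqrt n$.

\smallskip
$\bullet$ {\em The terms $m\geq2$.} Let $z=x\pm i\eta$ with $\eta=\eta_m$. For all $u\in I$, \eq{Sbounds} and \eq{pairs} give
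$$p\leq\min\Big(\frac{2n}{\eta^4},\frac{8n}{\eta^2\ell^2}\Big)\leq\min\Big(\frac{2n}{\eta^4},\frac{8r}{\eta^2}\Big)\leq\frac{8\nu}{\eta^2}.$$
Thus \eq{V2} applies. The interval $I$ can be long, so we integrate $p$ over $u$ with Kato's smoothing argument \cite{Kato}.

Take $\Im z=\eta$, the other line being symmetric. By \eq{blocks}, $G_{11}=(v+A)^{-1}$, where $A=z-Z^*(z+sJ)^{-1}Z$ does not depend on $v$ and satisfies $\Im A=(A-A^*)/2i\geq\eta$. Hence
$$\eta\,G_{11}G_{11}^*\leq G_{11}(\Im A)G_{11}^*=-\Im G_{11}.$$
As a function of $v$, $G_{11}$ is analytic in the closed upper half plane and equals $1/v+O(v^{-2})$ at infinity. So $\int_\R(-\Im G_{11})\,dv=\pi$. Since $S=(z+sJ)^{-1}ZG_{11}$ and $du=s\,dv$, we obtain
$$\int_Ip\,du\leq\frac{\pi s}\eta\,\|(z+sJ)^{-1}Z\|_2^2\leq\frac{2\pi n}{s\eta}\Big(2+\frac{|x|}\eta\Big)^2 .$$
The last step uses $s/|z\pm s|\leq1+|z|/\eta$.

Now $|g'(z)|\leq C\omega e^{4\omega\eta}(1+\omega|x|)^{-4}$, and $|x|/\eta\leq100\,\omega|x|$ by \eq{scales2}. As $V_m$ is a seminorm, \eq{V2} gives
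$$V_m(\Phi_{s,I})\leq C\,5^{-m/2}e^{4\omega\eta_m}\frac n{s\eta_m}\leq C\,5^{-m/2}e^{4\omega\eta_m}\sqrt{\frac{nr}\nu}.$$

\smallskip
We sum over $m$ with \eq{summ}. By \eq{rate}, $\sqrt{nr/\nu}=n\sqrt\delta\,k/\nu$, and $\nu\geq r/k^2$. Therefore
\begin{equation}\label{std}
\sum_{m\geq1}V_m(\Phi)\leq C\,r^{1/3}\sqrt{\frac{nr}\nu}\leq C\,\frac{k^3}{r^{2/3}}\,n\sqrt\delta\leq C\,n\sqrt\delta .
\end{equation}

\subsection{The number of copies}

\begin{theorem}\label{thfid}
For $r\geq1$, $d\geq\max(r,2)$ and $0<\eps\leq\eps_0$, we have $n_{\rm fid}\asymp\NN(r,\eps^2)$.
\end{theorem}

\begin{proof}
By theorem \ref{thParseval}, \eq{bias} and \eq{std}, the estimator $\hat\Phi/n$ has mean square error at most $C\delta$. With $\delta=c\eps^2$, it is within $\eps$ of $F$ with probability at least $19/20$. Together with \eq{poisson}, this is the upper bound.

For the lower bound with $r$ large, apply theorem \ref{thpair} with $\lfloor r/2\rfloor$ in place of $r$, with $k=\lceil3\log r\rceil$ and $\delta=C\eps^2\leq1$. Then $D\leq r\leq d$. Take $\sigma=1/D$ on $\C^D\subset\C^d$. The two fidelities differ by more than $2\eps$, and rotations of $\rho_0,\rho_1$ within $\C^D$ do not change them. An estimator would therefore distinguish the two rotated states, and we conclude as in theorem \ref{thrank}.

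For bounded $r$, take $\sigma={\rm diag}(0,1)$, $\rho_0={\rm diag}(1,0)$ and $\rho_1={\rm diag}(1-9\eps^2,9\eps^2)$. The fidelities are $0$ and $3\eps$, so $n_{\rm fid}\geq1/(27\eps^2)$.
\end{proof}

\section{Application to matrix product states}

The reductions between matrix product states and ranks used here are those of \cite{SW}, and the truncation argument goes back to \cite{VC}. What is new is the input: proposition \ref{proptest}, and theorem \ref{thpair} with $k$ large enough for its error to be summed along the chain.

\begin{theorem}\label{thMPS}
There is an absolute constant $C_0$ such that, for $L\geq2$, $r\geq C_0\log L$, $d\geq2r$ and $0<\eps\leq\eps_0$,
$$c\ \NN_{\log(rL)}\Big(r,\frac{\eps^2}L\Big)\ \leq\ n_{\rm MPS}\ \leq\ C\,\frac{\log(rL)}{\log r}\ \NN\Big(r,\frac{\eps^2}L\Big).$$
In particular, fix $\kappa\in(0,1]$ and let $L$ be large with $L^\kappa\leq r\leq L^{1/\kappa}$. Then $n_{\rm MPS}$ is of order $Lr^2/(\eps^2\log^2r)$, with constants depending only on $\kappa$.
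\end{theorem}

\begin{proof}
We take $C_0$ large, so that $r$ is large.

\smallskip
$\bullet$ {\em Upper bound.} Let $\rho_j$ be the reduced state of $\psi$ on the sites $1,\dots,j$, and let $P_j$ project on $r$ top eigenvectors of $\rho_j$. The vector $\varphi=P_1P_2\cdots P_{L-1}\psi$ has bond dimension $r$, because the projectors applied after $P_j$ act on one side of the $j$-th cut. For any vector $\zeta$,
$$\|\psi-P_j\zeta\|^2=\|(1-P_j)\psi\|^2+\|P_j(\psi-\zeta)\|^2\leq\tail_r(\rho_j)+\|\psi-\zeta\|^2 .$$
So $\|\psi-\varphi\|^2\leq\sum_j\tail_r(\rho_j)$. The distance between two pure states is the sine of their angle. If $\psi$ is $\eps$-far, it follows that $\tail_r(\rho_j)\geq\eps^2/L$ for some $j$.

The projectors $\Pi_\lambda$ of the sites $1,\dots,j$ are central in the group algebra, so they commute with the permutations of the copies of the sites $1,\dots,j'$ for $j'\geq j$. The diagrams of all cuts can thus be measured on the same sample. Run the test of proposition \ref{proptest} at every cut, with accuracy $\eps^2/L$, on $R=\lceil4\log(10L)/\log r\rceil$ independent samples. Reject if some cut rejects at least $R/2$ times.

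A cut of rank at most $r$ does so with probability at most $2^Rr^{-R/2}\leq r^{-R/4}\leq1/(10L)$. A cut with tail at least $\eps^2/L$ does so with probability at least $9/10$, by Markov's inequality. With \eq{poisson}, this gives the upper bound.

\smallskip
$\bullet$ {\em Lower bound.} Apply theorem \ref{thpair} with $k=\lceil2\log(10rL)\rceil$ and $\delta=C\eps^2/L\leq1/L$. Its hypotheses hold, since $k\leq r/4$ and $n\geq r^2L/k^4\geq k^2$. Group the sites into $\lfloor L/2\rfloor$ adjacent pairs, and put any remaining site in a fixed state. Under hypothesis $b\in\{0,1\}$, each pair carries a purification of $\rho_b$ in $\C^D\otimes\C^D$, rotated by independent Haar unitaries on its two sites.

Under hypothesis 0 the bond dimension is $r$. Under hypothesis 1, let $\psi_1$ be the state of the first pair, and let $\varphi$ be any vector of bond dimension $r$. There is a projector $P$ of rank at most $r$ on the first site with $P\varphi=\varphi$, and $\|P\psi_1\|^2\leq1-\tail_r(\rho_1)$. Contracting $\varphi$ with $\psi_1$ therefore leaves a vector of squared norm at most $(1-c\delta)\|\varphi\|^2$ on the other sites, and this vector still has bond dimension $r$. By induction, the squared overlap of the whole state with a unit vector $\varphi$ is at most
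$$(1-c\delta)^{\lfloor L/2\rfloor}\leq1-\eps^2,$$
if the constant in $\delta$ is large enough. So the state is $\eps$-far.

Now give the tester an independent Poisson number of copies of each pair, of mean $n$. Except with probability $Le^{-n/8}\leq1/10$, these contain $n/2$ copies of the whole state. Under $U(D)\times U(D)$, the space ${\rm Sym}^N(\C^D\otimes\C^D)$ is a multiplicity free sum of irreducible representations, indexed by the diagram $\lambda$ of the first site. By Schur's lemma, the averaged sample of one pair is a mixture of fixed states with weights $\PP_{n\rho_b}(\lambda)$.
The two hypotheses thus give samples at distance at most $\frac L2\,re^{-k/2}\leq1/20$. A tester with at most $n/2$ copies would distinguish them with advantage at least $\frac13\cdot\frac9{10}$. Hence $n_{\rm MPS}>n/2$.
\end{proof}

\section{Conclusion}

Working with the full matrix gave one identity, \eq{parseval}, from which both the estimators and the lower bounds follow. It determines the cost of rank testing and of fidelity estimation up to constants, and that of testing matrix product states of polynomial bond dimension.

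Some questions are not answered here. We counted copies only, and we do not claim that the observable used for the fidelity can be measured efficiently. For matrix product states, logarithmic factors remain undetermined when $r$ is smaller than every power of $L$, and our lower bound does not cover $r<C_0\log L$.

\begin{thebibliography}{99}

\bibitem{BST} A. Bakshi, A. V. Singh, X. Tan, Optimal spectrum estimation, arXiv:2609.30171.

\bibitem{CWZ} K. Chen, Q. Wang, Z. Zhang, Local test for unitarily invariant properties of bipartite quantum states, arXiv:2404.04599.

\bibitem{CGW1} Z. Chen, M. Gao, Q. Wang, Optimal von Neumann entropy estimation, arXiv:2608.11151.

\bibitem{CGW2} Z. Chen, M. Gao, Q. Wang, Optimal trace distance estimation, arXiv:2611.32530.

\bibitem{Eynard} B. Eynard, A matrix model for plane partitions, arXiv:0905.0535.

\bibitem{FOW} M. Fanizza, R. O'Donnell, C. Wadhwa, Spectrum estimation is almost as hard as tomography, arXiv:2607.29680.

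\bibitem{FH} R. Ferreira Pinto Jr., N. Harms, Testing support size more efficiently than learning histograms, STOC 2025.

\bibitem{GP} A. Gily\'en, A. Poremba, Improved quantum algorithms for fidelity estimation, arXiv:2203.15993.

\bibitem{GB} M. Gu\c t\u a, C. Butucea, Quantum U-statistics, J. Math. Phys. 51 (2010), 102202.

\bibitem{HT} U. Haagerup, S. Thorbj\o rnsen, A new application of random matrices: ${\rm Ext}(C^*_{\rm red}(F_2))$ is not a group, Ann. of Math. 162 (2005), 711--775.

\bibitem{HC} Harish-Chandra, Amer. J. Math. 79 (1957), 87--120.

\bibitem{IZ} C. Itzykson, J.-B. Zuber, J. Math. Phys. 21 (1980), 411--421.

\bibitem{Kato} T. Kato, Wave operators and similarity for some non-selfadjoint operators, Math. Ann. 162 (1966), 258--279.

\bibitem{LP} G. Last, M. Penrose, Poisson process Fock space representation, chaos expansion and covariance inequalities, Probab. Theory Related Fields 150 (2011), 663--690.

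\bibitem{LJ} G. J. Lee, S. Jo, Fidelity estimation to a known quantum state is nearly quadratic in the smaller rank, arXiv:2608.01770.

\bibitem{LL} B. Lovitz, A. Lowe, Nearly tight bounds for testing tree tensor network states, arXiv:2410.21417.

\bibitem{LT} Lowe and Tan, preprint (2026), as reported in section 1.6 of \cite{WangRef}.

\bibitem{MdW} A. Montanaro, R. de Wolf, A survey of quantum property testing, arXiv:1310.2035.

\bibitem{OC} N. O'Connell, A path-transformation for random walks and the Robinson--Schensted correspondence, Trans. Amer. Math. Soc. 355 (2003), 3669--3697.

\bibitem{OW} R. O'Donnell, J. Wright, Quantum spectrum testing, STOC 2015, arXiv:1501.05028.

\bibitem{PSTW} A. Pelecanos, J. Spilecki, E. Tang, J. Wright, The Keyl--Werner algorithm is not optimal for spectrum estimation, arXiv:2607.27117.

\bibitem{SW} M. Soleimanifar, J. Wright, Testing matrix product states, SODA 2022, arXiv:2201.01824.

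\bibitem{UNWT} T. Utsumi, Y. Nakata, Q. Wang, R. Takagi, Quantum algorithms for Uhlmann transformation, preprint (2025).

\bibitem{VV} G. Valiant, P. Valiant, Estimating the unseen: an $n/\log n$-sample estimator for entropy and support size, shown optimal via new CLTs, STOC 2011.

\bibitem{VC} F. Verstraete, J. I. Cirac, Matrix product states represent ground states faithfully, Phys. Rev. B 73 (2006), 094423.

\bibitem{WangRef} Q. Wang, Estimating fidelity to a reference quantum state, arXiv:2606.26034.

\bibitem{Wang} Q. Wang, A unified complexity framework for quantum property testing, arXiv:2608.02600.

\bibitem{WY} Y. Wu, P. Yang, Chebyshev polynomials, moment matching, and optimal estimation of the unseen, Ann. Statist. 47 (2019), 857--883.

\end{thebibliography}
\end{document}
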